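# Counting the solutions of random k-SAT up to the condensation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For large k we give a deterministic polynomial-time algorithm that, with high probability, approximates the number of solutions of a random k-SAT formula to inverse-polynomial relative error. It works at every clause density up to $2^k\ln2-\frac32\ln2-\varepsilon$, which is within an additive constant of the satisfiability threshold. Previous algorithms reached density $2^k/\mathrm{poly}(k)$. In the same range we prove the Monasson–Zecchina formula for the exponential growth rate of the number of solutions.

## 1. Introduction

Let $\Phi(n,m)$ consist of $m$ independent clauses, each a uniformly random ordered $k$-tuple of literals on distinct variables from $[n]$. Write $Z(\Psi)$ for the number of solutions of a formula $\Psi$. Up to which density $\alpha=m/n$ can $Z$ be approximated in polynomial time?

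Three densities are relevant for large $k$.

- The satisfiability threshold is $2^k\ln2-\frac{1+\ln2}2+o_k(1)$ [11, 13].
- The condensation threshold, above which boundedly many clusters should dominate the solution space, is predicted [19] to be $\alpha_*+o_k(1)$, where
$$\alpha_*=2^k\ln2-\tfrac32\ln2 .$$
This is about $0.19$ below the satisfiability threshold.
- The best known algorithm for finding one solution reaches $(1-o_k(1))2^k\ln k/k$ [8]. Low-degree algorithms fail at a constant multiple of that density [5].

### Previous results

Montanari and Shah [23] approximated $\frac1n\ln Z$ for a softened model at densities up to about $2\ln k/k$. Galanis, Goldberg, Guo and Yang [15] gave the first relative approximation of $Z$ at density $2^{\Omega(k)}$. He, Wu and Yang [18] reached $2^{k/3}/\mathrm{poly}(k)$.

The best counting result we know is that of Chen, Lonkar, Wang, Yang and Yin [7]. It reaches density $2^k/\mathrm{poly}(k)$, with relative error $\xi$ in time $(n/\xi)^{\mathrm{poly}(k,\alpha)}$. He, Li and Yang [17] recently gave a much faster sampler for $\alpha\le2^k/k^{16}$. All these densities lie below the search barrier.

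Monasson and Zecchina [22] predicted the limit of $\frac1n\ln Z$. Their formula was proved for $k=2$ [1], and for general $k$ in the Gibbs uniqueness regime [6]. At high densities, Coja-Oghlan, Müller and Ravelomanana [9] analysed belief propagation at positive temperature, assuming replica symmetry. Wang, Yin, Yu and Zhang [24] recently located the reconstruction threshold. Their analysis uses local weak convergence of the uniform measure and covers densities up to $2^k(\ln2-1/\ln k)$. Local convergence is the scale of accuracy relevant to Theorem 2 below, but it does not give a relative approximation of $Z$.

For other models, recent work goes beyond uniqueness by zero-freeness on random regular graphs [26, 27] and by edge insertion for colourings and NAE-SAT [16].

### New results

**Theorem 1.** Let $\varepsilon\in(0,1)$, let $A\ge1$ be an integer, and let $k\ge k_0(\varepsilon,A)$. There is a deterministic algorithm with running time $O(n^{cA})$, where $c$ is an absolute constant, with the following property. For all large $n$ and all $m\le(\alpha_*-\varepsilon)n$, with probability at least $1-n^{-A}$ the formula $\Phi=\Phi(n,m)$ is satisfiable and the output $\hat Z$ satisfies
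$$|\ln\hat Z-\ln Z(\Phi)|\le n^{-A}.$$

Thus counting is possible far above the density at which we know how to find a solution. The exponent of the running time does not depend on $k$ or $\alpha$.

For the second result put
$$S(y)=\frac1{1+e^{-y}},\qquad F(y_1,\dots,y_r)=-\ln\Big(1-\prod_{j=1}^rS(y_j)\Big).$$
Given a law $\nu$ on $\mathbb R$, let $y_1,y_2,\dots$ be i.i.d. with law $\nu$. Let $\Sigma_0,\Sigma_1$ be independent, each a sum of $\mathrm{Poisson}(k\alpha/2)$ independent copies of $F(y_1,\dots,y_{k-1})$. Let $\mathcal R\nu$ be the law of $\Sigma_1-\Sigma_0$, and set
$$\mathcal B(\nu)=\mathbb E\ln\big(e^{-\Sigma_0}+e^{-\Sigma_1}\big)+\alpha(k-1)\,\mathbb EF(y_1,\dots,y_k).$$

**Theorem 2.** Let $k\ge k_0(\varepsilon,1)$ and $0<\alpha\le\alpha_*-\varepsilon$. The iterates of $\mathcal R$, started from the point mass at $0$, converge in the Wasserstein metric $W_2$ to a fixed point $\nu$. Moreover
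$$\tfrac1n\ln Z(\Phi(n,\lfloor\alpha n\rfloor))\to\mathcal B(\nu)\quad\text{in probability.}$$

This is the Monasson–Zecchina formula in log-odds coordinates. It is predicted to fail above condensation, so the range is conjecturally optimal up to $\varepsilon$.

Unlike [7], Theorem 1 does not give arbitrarily small error for a fixed $k$, because $k_0$ depends on $A$. The algorithm neither finds nor samples solutions.

### Method

We start from the idea of Efthymiou's paper on counting colourings [14]. One telescopes $Z$ along a sequence of sub-instances, and treats each factor by a second such sequence. The error is then governed by the effect of one constraint at a time in a random sub-instance, and worst-case boundary conditions are not needed.

We nest this construction to logarithmic depth. The resulting recursion is of Weitz type [25, 21]. Its analysis has three parts.

1. **Errors add in squares.** About $k2^k$ clauses meet a variable. When they are inserted one at a time, their errors nearly form a martingale. Summing them costs about $2^{k/2}$.
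2. **Each clause damps errors by about $0.6^k$.** This needs most marginals to be near $1/2$. We deduce that from a count of pairs of solutions and a lower bound on $Z$.
3. **Damping is decoupled from error.** The recursion runs far past the tree-like radius, so large errors might occur exactly where damping fails. We first pin $\log_2n$ variables. The variables pinned later are exchangeable with these, which removes the correlation.

## 2. The algorithm

A formula is a list of clauses, labelled by distinct increasing *times*. The algorithm uses only their order. Write $\Psi-u$ for the formula obtained by deleting the variable $u$ and all clauses containing it. Write $\Psi|_{u=s}$ for the formula on the other variables obtained by *pinning* $u$ to $s\in\{0,1\}$.

For a literal $x$ and a clause $C$ define
$$L(\Psi)=\ln\max\{Z(\Psi),1\},\qquad h(\Psi,x)=L(\Psi|_{x=0})-L(\Psi|_{x=1}),\qquad \ell(\Psi,C)=L(\Psi)-L(\Psi\wedge C).$$
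All three are at most $n$ in absolute value.

**Removing a variable.** Take the clauses of $\Psi$ containing the literal of $u$ that is false when $u=s$, and delete that literal. Let $\Pi_s$ be the resulting set of pairs (time, shortened clause). Let $\Psi^{s,t}$ be $\Psi-u$ together with the clauses of $\Pi_s$ of time less than $t$. These formulas interpolate between $\Psi-u$ and $\Psi|_{u=s}$, so
$$h(\Psi,u)=\sum_{(t,C)\in\Pi_1}\ell(\Psi^{1,t},C)-\sum_{(t,C)\in\Pi_0}\ell(\Psi^{0,t},C).\tag{1}$$

**Adding a clause.** For $C=(x_1,\dots,x_r)$ let $\Psi_j$ be $\Psi$ with $x_1,\dots,x_{j-1}$ pinned to false. Call $C$ *flexible* in $\Psi$ if all $2^r$ assignments of its variables extend to solutions of $\Psi$. In that case the chain rule gives
$$\ell(\Psi,C)=F\big(h(\Psi_1,x_1),\dots,h(\Psi_r,x_r)\big).\tag{2}$$

**The estimates.** Set
$$a=2A+3,\qquad p=\lfloor\log_2n\rfloor,\qquad d_0=\Big\lfloor\frac{\log_2n}{20k}\Big\rfloor,\qquad d_1=\Big\lceil\frac{5a\log_2n}k\Big\rceil .$$
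Let $\hat h_0=0$. Given $\hat h_d$, make the following definitions.

- $\hat\ell_d(\Psi,C)$ is the right side of (2) with $\hat h_d$ in place of $h$. It is $0$ if $C$ is empty.
- $g_{d+1}(\Psi,u)$ is the right side of (1) with $\hat\ell_d$ in place of $\ell$.
- $\hat h_{d+1}(\Psi,u)$ is the point nearest to $g_{d+1}(\Psi,u)$ in the interval
$$I=\begin{cases}[-n,n],&d<d_0,\\ [\hat h_{d_0}(\Psi,u)-0.1,\ \hat h_{d_0}(\Psi,u)+0.1],&d\ge d_0.\end{cases}$$
- $\hat h_{d+1}(\Psi,\neg u)=-\hat h_{d+1}(\Psi,u)$.

Then $|\hat h_d|\le n+1$ and $0\le\hat\ell_d\le n+2$. The definitions commute with renaming and negating variables.

Call two variables adjacent if they share a clause. By induction, for $d\le d_0$ the value $\hat h_d(\Psi,u)$ depends only on the clauses lying within distance $d$ of $u$. We call this *locality*.

**The output.** For each assignment $\tau$ of the variables $1,\dots,p$ compute
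$$\hat L_\tau=(n-p)\ln2-\sum_{(t,C)\in\Phi|_\tau}\hat\ell_{d_1}\big((\Phi|_\tau)_{<t},\,C\big),\tag{3}$$
where the subscript $<t$ keeps the clauses of time less than $t$. Output $\hat Z=\sum_\tau e^{\hat L_\tau}$. Abort if the total number of recursive calls exceeds $n^{11a+3}$.

## 3. Probabilistic set-up

Fix
$$\Theta=200a,\quad b=(a+1)\Theta,\quad B=20b,\quad D=k2^k,\quad\delta=2^{-k/3},\quad\eta=\varepsilon^22^{-k}/100 .$$
We take $k$ large in terms of $\varepsilon$ and $A$, and then $n$ large. The symbols $O,\Omega,o$ refer to $n\to\infty$, with constants that may depend on $k$. The symbol $o_k(1)$ refers to $k\to\infty$. All bounds are uniform in $\alpha\le\alpha_*-\varepsilon$.

An event is *negligible* if it has probability $O(n^{-b})$. On such an event, a quantity of size $O(n)$ contributes $O(n^{-a})$ to any $L^\theta$ norm with $\theta\le\Theta$.

Until Section 6, $\Phi$ is a Poisson process of pairs $(t,C)$. The times have intensity $n\,dt$ on $[0,\alpha]$, and each $C$ is a uniform $k$-clause.

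A *restricted formula* is specified by deterministic data: a density $T\le\alpha$, a set $W\subset[n]$, and a pair $(s_v,t_v)\in\{0,1\}\times[0,\infty]$ for each $v\in W$. Keep a point $(t,C)$ of $\Phi$ if and only if

- $t<T$, and
- for every $v\in W$ occurring in $C$, its literal is false under $s_v$, and $t<t_v$.

Then delete the literals on $W$. The result is a formula on $V=[n]\setminus W$. A variable with $t_v=\infty$ is pinned.

We always have $|W|=O(\log n)$. Our estimates are uniform over $|W|\le K\log n$ for each fixed $K$, and $k_0$ does not depend on $K$.

Poisson thinning gives the following facts about a restricted formula $\Psi$.

- $\Psi$ is a Poisson process. Its law is invariant under permuting and negating the variables of $V$. Given its time and width, a clause is uniform.
- For fixed $u,s,t$, the formulas $\Psi^{s,t}$ and $\Psi|_{u=s}$ are restricted formulas with the same $T$ and one more element in $W$.
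- $\Psi-u$, $\Pi_0$ and $\Pi_1$ are independent. Each $\Pi_s$ is Poisson with total intensity at most $D$, and its clauses are uniform given time and width.
- Call a width $r$ *long* if $0.99k\le r\le k$. The expected number of clauses in $\Psi$ or $\Pi_s$ whose width is not long is $O(n^{-2B})$. Indeed, $\Phi$ has in expectation $O(n(|W|/n)^j)$ clauses with at least $j$ variables in $W$.

**Lemma 3.** Let $\Pi$ be one of these Poisson processes, with intensity $\kappa$ of total mass at most $M$, where $M\ge1$. Let $\theta\ge2$. There is $c_\theta$, depending only on $\theta$, such that the following hold.

(i) Let $\xi(t,C)$ be bounded and depend only on the points before time $t$ and on data independent of $\Pi$. If $\int\mathbb E|\xi|^\theta d\kappa\le My^\theta$, then
$$\Big\|\sum_\Pi\xi-\int\xi\,d\kappa\Big\|_\theta\le c_\theta\sqrt M\,y,\qquad\Big\|\int\xi\,d\kappa\Big\|_\theta\le My .$$

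(ii) If $X(\Pi)$ is bounded and $\int\mathbb E|X(\Pi\cup\{(t,C)\})-X(\Pi)|^\theta d\kappa\le My^\theta$, then $\|X-\mathbb EX\|_\theta\le c_\theta\sqrt M\,y$.

*Proof.* Kunita's inequality [3, Theorem 4.4.23] bounds the $\theta$-th moment of the compensated sum by a constant, depending on $\theta$, times
$$\mathbb E\Big(\int\xi^2d\kappa\Big)^{\theta/2}+\mathbb E\int|\xi|^\theta d\kappa .$$
Hölder's inequality now gives (i).

The Clark–Ocone formula [20] expresses $X-\mathbb EX$ as the compensated sum of
$$\xi(t,C)=\mathbb E\big[X(\Pi\cup\{(t,C)\})-X(\Pi)\,\big|\,\text{points before }t\big].$$
So (ii) follows from (i) and Jensen's inequality. ∎

## 4. A priori estimates

Put
$$\Lambda=-\ln(1-2^{-k}),\qquad\varphi=\varphi(T)=\ln2-T\Lambda,\qquad z=z(T)=(\varphi-\eta)n .$$
Since $T\le\alpha_*-\varepsilon$, expanding $\Lambda$ gives
$$\varphi\ge(\ln2+\varepsilon-o_k(1))\,2^{-k}.\tag{4}$$
In particular $z>0$.

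### 4.1 Large sets of solutions are spread out

Call a restricted formula *spread* if every set $\mathcal S$ of at least $e^z$ of its solutions has the following property. Two independent uniform elements of $\mathcal S$ agree on more than a $\frac12+\delta$ fraction of $V$ with probability at most $e^{-\eta n}$.

**Lemma 4.** A restricted formula is spread with probability $1-e^{-\Omega(n^{1/3})}$.

The pair count below is classical [2, 4]. The idea of discarding solutions with unusually large clusters comes from [12, 10].

*Proof.* Delete the clauses of width less than $k$; this only adds solutions. Except with the stated probability, the number of remaining clauses is $Tn+O(n^{2/3})$. Condition on this number. The clauses are then independent and uniform. Let $H$ be the binary entropy in nats, and let $y$ be the fraction of variables on which a pair agrees.

*Far pairs: $\frac12+\delta\le y\le1-k^{-3}$.* A clause is violated by both assignments with probability at most $(y/2)^k$. Since $T2^{-k}\le\ln2$, the expected number of pairs of solutions with agreement $y$ is at most $e^{(2\varphi+\psi(y))n+o(n)}$, where
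$$\psi(y)=H(y)-\ln2+y^k\ln2+3\cdot2^{-k}.$$
We have $\psi\le-2^{-k}$ throughout this range:

- For $y\le0.6$, use $H(y)-\ln2\le-2\delta^2$ and $2^{-2/3}>0.6$.
- For $0.6\le y\le1-k^{-1/2}$, use $H(y)\le H(0.6)<\ln2$ and $y^k\le e^{-\sqrt k}$.
- For $x=1-y\in[k^{-3},k^{-1/2}]$, use $H(y)\le x(1+3\ln k)$ and $1-y^k\ge\frac12\min\{kx,1\}\ge\frac12\sqrt k\,x$.

So the expected number of far pairs is at most $e^{(2\varphi-8\eta)n}$.

*Near pairs: $y>1-k^{-3}$.* If $\varphi\ge k^{-2}$, each assignment is near at most $e^{H(k^{-3})n}\le e^{(\varphi-3\eta)n}$ assignments. Near pairs then have probability at most $e^{-2\eta n}$ in $\mathcal S$.

Suppose instead that $\varphi<k^{-2}$. Then $\lambda=kT/(2^k-1)$ equals $k\ln2+o_k(1)$, so $q=e^{-\lambda}$ equals $(1+o_k(1))2^{-k}$.

Fix an assignment $\sigma$ and condition on its being a solution. The clauses are now independent and uniform among those satisfied by $\sigma$. Replace their number by a Poisson variable with the same mean. This costs a factor $O(\sqrt n)$ in upper bounds on nonnegative expectations.

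A clause is *critical for $v$* if the literal of $v$ is its only true literal. Different variables have independent families of critical clauses, each of size $\mathrm{Poisson}(\lambda+o(1))$. Let $\mathrm{fr}(\sigma)$ count the variables with no critical clause. Call $\sigma$ *wild* if $\mathrm{fr}(\sigma)>(1+\varepsilon/2)qn$. By Chernoff's bound this has probability at most $e^{-\varepsilon^2qn/12+o(n)}$. So the expected number of wild solutions is at most $e^{(\varphi-8\eta)n}$.

Suppose flipping a set $U$ with $|U|\le k^{-3}|V|$ gives another solution. Then for each $v\in U$, every clause critical for $v$ contains another variable of $U$. For a given $v\in U$ this event has probability at most
$$e^{-\lambda(1-k^{-2})}+o(1)=(1+o_k(1))q,$$
and it contains the event that $v$ has no critical clause. By independence,
$$\sum_U\mathbb E\big[2^{-\mathrm{fr}(\sigma)};\ \text{flipping }U\text{ gives a solution}\big]\le\sum_U\Big((1+o_k(1))\frac q2\Big)^{|U|}\Big(1-\frac q2+o(1)\Big)^{|V|-|U|}\le e^{o_k(1)qn}.$$
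Hence the expected number of near pairs whose first member is not wild is at most
$$\exp\Big(n\big[\varphi+(1+\varepsilon/2+o_k(1))\,2^{-k}\ln2\big]\Big)\le e^{(2\varphi-8\eta)n},$$
where we used (4).

By Markov's inequality, with probability $1-3e^{-\eta n}$ none of these counts exceeds its stated bound by a factor $e^{\eta n}$. Dividing by $|\mathcal S|$ or $|\mathcal S|^2$ proves the lemma. ∎

Let $\mathcal S$ be a set of at least $e^z$ solutions of a spread formula, and let $\sigma$ be uniform in $\mathcal S$. Put $m_v=2\mathbb P(\sigma_v=1)-1$. If $y$ is the agreement of two independent samples, then
$$\frac1{|V|}\sum_vm_v^2=\mathbb E(2y-1)\le3\delta.\tag{5}$$

For a satisfiable $\Psi$, let $\pi=\pi(\Psi,C)$ be the fraction of its solutions that violate $C$. Put $\pi=0$ if $\Psi$ is unsatisfiable. Suppose $\Psi$ is spread, $Z(\Psi)\ge e^z$, and $C$ is a uniform $k$-clause. Then $\mathbb E_C\pi^2\le\mathbb E(y/2)^k$, so
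$$\mathbb E_C\,\pi=2^{-k},\qquad\operatorname{Var}_C\pi\le3k\delta\,4^{-k}.\tag{6}$$

### 4.2 There are many solutions

Define the truncated quantities
$$Y(\Psi)=(\ln Z(\Psi)-z)_+,\qquad\ell^*(\Psi,C)=Y(\Psi)-Y(\Psi\wedge C)\in[0,n].$$
A literal counts as a clause of width one. Note that $\ell^*\le-\ln(1-\pi)$, and that $\ell^*(\Psi,C)\le\ell^*(\Psi,x_1)$ if $x_1$ is a literal of $C$.

**Lemma 5.** Let $\Psi$ be a restricted formula, $x$ a literal, and $C$ an independent uniform clause of long width $r$. Then
$$\|\ell^*(\Psi,x)\|_B\le4^k,\qquad\mathbb E\big[\ell^*(\Psi,C)^B;\ \pi>3/4\big]\le2^{-k^2/4}.$$

*Proof.* Let $G_w$ be the supremum of $\|\ell^*(\Psi,x)\|_B$ over literals and restricted formulas with $|W|\le w$.

If $Y(\Psi)=0$ then $\ell^*=0$. Suppose $Y(\Psi)>0$ and $\Psi$ is spread. The event $\pi>3/4$ requires each of $x_2,\dots,x_r$ to be false in more than $3/4$ of the solutions. Given $\Psi$ and $x_1$, by (5) this has probability at most $(7\delta)^{r-1}\le2^{-0.3k^2}$. With Lemma 4 we get, for $|W|\le w$,
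$$\mathbb E\big[\ell^*(\Psi,C)^B;\ \pi>3/4\big]\le2^{-0.3k^2}G_w^B+o(1).\tag{7}$$
When $\pi\le3/4$ we have $\ell^*\le\ln4$.

Let $x$ be the literal that is true when $u=s$. We have $Z(\Psi)\le2Z(\Psi-u)$ and $Z(\Psi\wedge x)=Z(\Psi|_{u=s})$. Telescoping gives
$$\ell^*(\Psi,x)\le\ln2+\sum_{(t,C)\in\Pi_s}\ell^*(\Psi^{s,t},C).$$
By Lemma 3(i) and (7),
$$G_w\le\ln2+(1+c_B)D\big(\ln4+2^{-0.3k^2/B}G_{w+1}+o(1)\big)\le3^k+\tfrac12G_{w+1}.$$
Iterate this $\lceil\log_2n\rceil$ times and finish with the trivial bound $n$. This gives $G_w\le2\cdot3^k+1\le4^k$. The second claim now follows from (7). ∎

Call a restricted formula *good* if it is spread and $Y\ge\eta n/2$.

**Lemma 6.** A restricted formula is good outside a negligible event. If $W=\emptyset$, then also $\|Y-\mathbb EY\|_B=O(\sqrt n)$.

*Proof.* First let $W=\emptyset$, and put $Y_t=(\ln Z(\Phi_{<t})-z(t))_+$. Then $Y_0=\eta n$. Between arrivals, $Y_t$ grows at rate $n\Lambda\mathbf 1\{Y_t>0\}$. At an arrival it drops by $\ell^*$. Hence
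$$\mathbb EY_T=\eta n+n\int_0^T\Big(\Lambda\,\mathbb P(Y_t>0)-\mathbb E\,\ell^*(\Phi_{<t},C)\Big)dt.\tag{8}$$

Put
$$J(\pi)=\Lambda+\frac{\pi-2^{-k}}{1-2^{-k}}+8(\pi-2^{-k})^2 .$$
By Taylor's theorem, $-\ln(1-\pi)\le J(\pi)$ for $\pi\le3/4$. For $\pi>3/4$ we have $J(\pi)\ge1$. Therefore
$$\ell^*\le J(\pi)\mathbf 1\{Y_t>0\}+(\ell^*)^B\mathbf 1\{\pi>3/4\}.$$
By (6) and Lemmas 4 and 5,
$$\mathbb E\,\ell^*\le\Lambda\,\mathbb P(Y_t>0)+25k\delta4^{-k}.$$
So (8) gives $\mathbb EY_T\ge\eta n-25k\delta2^{-k}n\ge0.9\eta n$.

Adding a uniform clause changes $Y_T$ by at most $4^k$ in $L^B$, by Lemma 5. Lemma 3(ii) gives $\|Y_T-\mathbb EY_T\|_B=O(\sqrt n)$. Thus $Y_T\ge0.8\eta n$ except with probability $O(n^{-B/2})$.

A general restricted formula has at least as many solutions as $\Phi_{<T}$ with each $v\in W$ pinned to $s_v$. Pin these variables one at a time. By Lemma 5, the total decrease of $Y$ has $L^B$ norm at most $4^k|W|=O(\log n)$. Markov's inequality and Lemma 4 finish the proof. ∎

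**Lemma 7.** Let $2\le\theta\le\Theta$, let $\Psi$ be a restricted formula, and let $C$ be an independent uniform clause of width $r\le k$.

(a) $C$ is flexible outside a negligible event.

(b) If $\Psi$ is good, then $\mathbb E_C\,\pi^\theta\le2\cdot0.6^{\theta r}$.

(c) If $r$ is long, then $\|\ell(\Psi,C)\|_\theta\le5\cdot0.6^r$.

*Proof.* (a) Each of the $2^r$ pinnings of the variables of $C$ is a restricted formula. Apply Lemma 6.

(b) Expose the literals in order, keeping the set of solutions that falsify all literals exposed so far. Suppose this set has size at least $e^z$. By (5), the next literal is false on at most a $0.55$ fraction of it, except with probability $400\delta$. If the size ever drops below $e^z$, then $\pi\le e^{-\eta n/2}$. Hence
$$\mathbb E_C\,\pi^\theta\le(0.55^\theta+400\delta)^r+e^{-\eta n}\le2\cdot0.6^{\theta r}.$$

(c) Outside a negligible event, $\Psi$ and all the pinnings in (a) are good. Then $\ell=\ell^*=-\ln(1-\pi)$. This is at most $2\pi$ if $\pi\le3/4$. Otherwise it exceeds $1$, so $\ell^\theta\le(\ell^*)^B$. By (b) and Lemma 5,
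$$\|\ell\|_\theta\le3\cdot0.6^r+2^{-k^2/(4\theta)}+O(n^{-a})\le5\cdot0.6^r.\qquad∎$$

## 5. The recursion contracts

Call a restricted formula *seeded* if at least $p$ of its variables in $W$ are pinned. For $0\le d\le d_1$ put $w_d=p+(k+1)(d_1+2-d)$, which is $O(\log n)$. For $2\le\theta\le\Theta$ define
$$e_d(\theta)=\sup\|\hat h_d(\Psi,u)-h(\Psi,u)\|_\theta,\qquad f_d(\theta)=\sup\|\hat\ell_d(\Psi,C)-\ell(\Psi,C)\|_\theta .$$
The first supremum is over seeded $\Psi$ with $|W|\le w_d$ and over $u\in V$. The second is over seeded $\Psi$ with $|W|\le w_d-k$ and over long $r$, with $C$ an independent uniform $r$-clause. All implied constants below are uniform in $d$.

Since $\hat\ell_0=-\ln(1-2^{-r})$ and $0.6^{0.99}<2^{-0.729}$, Lemma 7(c) gives
$$f_0(\theta)\le2^{-0.72k}.\tag{9}$$

### 5.1 The variable step

**Lemma 8.** Let $d<d_1$, and let $\Psi$ be seeded with $|W|\le w_{d+1}$. Then
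$$\|g_{d+1}(\Psi,u)-h(\Psi,u)\|_\theta\le2^{0.51k}f_d(\theta)+O(n^{-a}).$$

*Proof.* Fix $s$, let $\kappa$ be the intensity of $\Pi_s$, and put
$$\xi(t,C)=\hat\ell_d(\Psi^{s,t},C)-\ell(\Psi^{s,t},C).$$
By (1) it suffices to bound $\sum_{\Pi_s}\xi$ for $s=0,1$. The function $\xi$ depends only on $\Psi-u$ and the points of $\Pi_s$ before $t$. Lemma 3(i) gives
$$\Big\|\sum_{\Pi_s}\xi-\int\xi\,d\kappa\Big\|_\theta\le c_\theta\sqrt D\,f_d(\theta)+O(n^{-a}).$$

To bound the integral, fix $t$ and the ordered variables of a long flexible clause $C$. Let $\langle\cdot\rangle$ denote the average over its $2^r$ sign patterns. Write $\pi=1-e^{-\ell}$ and
$$\hat\pi=1-e^{-\hat\ell_d}=\prod_jS(\hat h_d(\Psi_j,x_j)).$$
Both $\pi$ and $\hat\pi$ sum to $1$ over the sign patterns. For $\hat\pi$, sum over the sign of $x_r$, then that of $x_{r-1}$, and so on, using $S(y)+S(-y)=1$. Moreover
$$|\xi-(\hat\pi-\pi)|=\Big|\int_\ell^{\hat\ell_d}(1-e^{-y})\,dy\Big|\le\max\{\pi,\hat\pi\}\,|\xi| .$$
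We have $\langle\hat\pi-\pi\rangle=0$ and $\langle\max\{\pi,\hat\pi\}^2\rangle\le2^{1-r}$. By Cauchy–Schwarz,
$$|\langle\xi\rangle|\le2^{(1-r)/2}\,\langle|\xi|^\theta\rangle^{1/\theta}.$$

The measure $\kappa$ is invariant under sign changes, so $\int\xi\,d\kappa=\int\langle\xi\rangle\,d\kappa$. By Lemmas 3(i) and 7(a), this has $L^\theta$ norm at most
$$D\,2^{(1-0.99k)/2}f_d(\theta)+O(n^{-a}).$$
Finally, $2\big(c_\theta\sqrt D+D\,2^{(1-0.99k)/2}\big)\le2^{0.51k}$ for large $k$. ∎

### 5.2 Decoupling

**Lemma 9.** Let $1\le d\le d_1$ and $d'=\min\{d,d_0\}$, and suppose $e_{d'}(2)\le2^{-k/10}$. Let $\Psi$ be seeded with $|W|\le w_d-k$. Fix literals $x_1,\dots,x_j$ on distinct variables, where $j\le k$, and put
$$\Gamma_j=\prod_{i<j}S\big(\hat h_d(\Psi_i,x_i)\big),\qquad\Delta_j=\hat h_d(\Psi_j,x_j)-h(\Psi_j,x_j).$$
Then
$$\|\Gamma_j\Delta_j\|_\theta\le0.6^{\,j-1}\|\Delta_j\|_\theta+O(n^{-a}).$$

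*Proof.* **Step 1: symmetrisation.** Let $P$ be a set of $p$ pinned variables. Let $\Xi$ be the restricted formula obtained by dropping $P$ from $W$, so that $\Psi$ is a pinning of $\Xi$. Let $Q$ consist of $P$ and the variables of $x_1,\dots,x_{j-1}$. By sign symmetry we may assume that all of $Q$ is pinned to $0$ in $\Psi_j$. Thus $\Psi_j=\Xi|_{Q=0}$.

Permuting the names of the variables in $Q$ preserves the law of $\Xi$. It leaves $\Xi|_{Q=0}$, and hence $\Delta_j$, unchanged. Therefore
$$\mathbb E\big[\Gamma_j^\theta|\Delta_j|^\theta\big]=\mathbb E\big[\bar\Gamma\,|\Delta_j|^\theta\big],\tag{10}$$
where $\bar\Gamma$ is the average, over sequences $v_1,\dots,v_{j-1}$ of distinct elements of $Q$, of
$$\prod_{i<j}S\Big(\hat h_d\big(\Xi|_{Q\setminus\{v_i,\dots,v_{j-1}\}=0},\ v_i\big)\Big)^\theta .$$

Call a variable $v$ *biased* if $|\hat h_{d'}(\Xi,v)|>0.1$. Call $v\in Q$ *exceptional* if it is biased, or if it lies within distance $d_0$ of another element of $Q$ in $\Xi$.

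Suppose $v$ is not exceptional. By locality, pinning other elements of $Q$ does not change $\hat h_{d'}(\cdot,v)$. By the choice of the interval $I$, we then have $|\hat h_d(\cdot,v)|\le0.2$. So the factor belonging to $v$ is at most $S(0.2)^\theta\le0.55^\theta$.

Let
$$\gamma=\tfrac12\min_{2\le\theta\le\Theta}(0.6^\theta-0.55^\theta)>0,$$
which does not depend on $k$. If at most $\gamma|Q|$ elements are exceptional, then
$$\bar\Gamma\le(0.55^\theta+2\gamma)^{j-1}\le0.6^{\theta(j-1)}.$$
Always $\bar\Gamma\le1$. By (10), it remains to show that having more than $\gamma|Q|$ exceptional elements is negligible.

**Step 2: balls are small.** The ball of radius $d_0$ about a variable is dominated by a Galton–Watson tree with offspring $k\cdot\mathrm{Poisson}(D)$. The offspring has $L^B$ norm at most $3^k$. By Minkowski's inequality, generation $i$ has $L^B$ norm at most $3^{ki}$. The size of the ball thus has $L^B$ norm at most $4^{kd_0}\le n^{0.1}$. Except with probability $n^{1-0.1B}$, every such ball has at most $n^{0.2}$ variables.

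**Step 3: few variables are biased.** Fix a variable $v$ of $\Psi$. By Step 2 and symmetry, its ball in $\Xi$ misses $P$ with probability $1-o(1)$. In that case $\hat h_{d'}(\Xi,v)=\hat h_{d'}(\Psi,v)$.

Outside a negligible event, $|m_v|=\tanh(|h(\Psi,v)|/2)$ for the set of all solutions of $\Psi$. So (5) and Lemma 6 give $\mathbb P(|h(\Psi,v)|>0.05)\le6000\delta$. By Chebyshev's inequality,
$$\mathbb P(v\text{ is biased})\le6000\delta+400\,e_{d'}(2)^2+o(1)\le2^{-k/6}.$$
By symmetry this holds for every variable of $\Xi$.

Let $X$ be the number of biased variables. Adding a clause affects only variables within distance $d_0$ of it, so it changes $X$ by at most $kn^{0.1}$ in $L^B$. Lemma 3(ii) gives $\|X-\mathbb EX\|_B=O(n^{0.6})$. Hence $X\le2^{-k/7}n$ outside a negligible event.

**Step 4: counting exceptional elements.** By symmetry we may regard $Q$ as a uniformly random ordered set, independent of $\Xi$. Fix $\Xi$ satisfying the conclusions of Steps 2 and 3, and expose $Q$ in order.

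Given the earlier elements, each new element is biased or within distance $d_0$ of an earlier one with probability at most $2^{-k/8}$. So the number of such elements is dominated by $\mathrm{Bin}(|Q|,2^{-k/8})$. The same holds for the reverse order. Every exceptional element is counted in at least one of the two orders.

The probability of more than $\gamma|Q|$ exceptional elements is therefore at most
$$2\cdot2^{|Q|}\,2^{-k\gamma|Q|/16}.$$
Since $|Q|\ge p$, this is $O(n^{-b})$ once $k\gamma/16\ge b+1$. ∎

### 5.3 The clause step

**Lemma 10.** If $1\le d\le d_1$ and $e_{\min\{d,d_0\}}(2)\le2^{-k/10}$, then
$$f_d(\theta)\le2^{-0.72k}e_d(\theta)+O(n^{-a}).$$

*Proof.* With $\beta=\prod_{i\ne j}S(y_i)$ we have
$$0\le\partial_jF=\frac{\beta\,S(y_j)(1-S(y_j))}{1-\beta\,S(y_j)}\le\beta.\tag{11}$$
Suppose $C$ is flexible. In (2), replace $h$ by $\hat h_d$ one coordinate at a time, from first to last. By (11),
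$$|\hat\ell_d-\ell|\le\sum_{j=1}^r\Gamma_j\,|\Delta_j|\,R_j,\qquad R_j=\pi\big(\Psi_{j+1},(x_{j+1},\dots,x_r)\big).$$

The factors $\Gamma_j$ and $\Delta_j$ are determined by $\Psi,x_1,\dots,x_j$. Condition on these. Outside a negligible event $\Psi_{j+1}$ is good. Lemma 7(b) then bounds the conditional mean of $R_j^\theta$ by $2\cdot0.6^{\theta(r-j)}$.

Now apply Lemma 9 and $\|\Delta_j\|_\theta\le e_d(\theta)$. This gives
$$\|\hat\ell_d-\ell\|_\theta\le2r\cdot0.6^{\,r-1}e_d(\theta)+O(n^{-a}).$$
For long $r$ and large $k$, the coefficient is at most $2^{-0.72k}$. ∎

**Proposition 11.** For $1\le d\le d_1$, both $e_d(2)$ and $f_d(2)$ are at most $2^{-kd/5}+O(n^{-a})$.

*Proof.* First consider depths up to $d_0$, with $\theta=\Theta$. Projecting onto $[-n,n]$ cannot increase the distance to $h$. By (9) and Lemma 8, $e_1(\Theta)\le2^{-k/5}+O(n^{-a})$. For $d<d_0$, Lemmas 8 and 10 give
$$e_{d+1}(\Theta)\le2^{-k/5}e_d(\Theta)+O(n^{-a}),$$
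provided $e_d(2)\le2^{-k/10}$. By induction this proviso always holds, and
$$e_d(\Theta)\le2^{-kd/5}+O(n^{-a})\qquad(1\le d\le d_0).$$
In particular $e_{d_0}(\Theta)=O(n^{-1/100})$. The hypothesis of Lemma 10 now holds for every $d\ge1$.

Next let $d\ge d_0$ and $\theta=2$. Put $\Delta=\hat h_{d_0}-h$. Then
$$|\hat h_{d+1}-h|\le|g_{d+1}-h|+\operatorname{dist}(h,I)\le|g_{d+1}-h|+|\Delta|\,\mathbf 1\{|\Delta|>0.1\}.$$
The last term has second moment at most
$$10^{\Theta-2}\,\mathbb E|\Delta|^\Theta=O(n^{-\Theta/100})=O(n^{-2a}).$$
So Lemmas 8 and 10 give $e_{d+1}(2)\le2^{-k/5}e_d(2)+O(n^{-a})$. This proves the bound on $e_d(2)$. Lemma 10 gives the bound on $f_d(2)$. ∎

## 6. Proof of Theorem 1

The case $m=0$ is trivial. Take $\alpha=m/n$ and work first in the Poisson model.

**Accuracy.** Formula (3), with $\ell$ in place of $\hat\ell_{d_1}$, equals $L(\Phi|_\tau)$ exactly. Each $(\Phi|_\tau)_{<t}$ is seeded, and $2^{-kd_1/5}\le n^{-a}$. Integrating over the arrivals and using Proposition 11,
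$$\mathbb E\,|\hat L_\tau-L(\Phi|_\tau)|=O(n^{1-a}).$$
There are at most $n$ choices of $\tau$. Apply Markov's inequality and Lemma 6 to each. Except with probability $O(n^{2+A-a})=O(n^{-A-1})$, every $\Phi|_\tau$ is satisfiable and every error is at most $\frac12n^{-A}$. On this event $|\ln\hat Z-\ln Z|\le\frac12n^{-A}$.

**Time.** Let $N_d$ be the supremum, over restricted formulas, of the expected number of calls needed to evaluate $\hat h_d$. Integrating over $\Pi_0$ and $\Pi_1$ gives
$$N_{d+1}\le1+2kD\,N_d+\mathbf 1\{d\ge d_0\}N_{d_0}.$$
Hence $N_d\le4^{kd}$, and $N_{d_1}=O(n^{10a})$. The expected total number of calls is $O(n^{10a+2})$. The algorithm therefore aborts with probability $O(n^{-a-1})$.

By (11), $F$ is $1$-Lipschitz in each argument. So are the sums and the projections. The total rounding error is thus at most the sum of the individual rounding errors. Arithmetic with $O(n)$ bits makes it smaller than $\frac12n^{-A}$, at a cost per call that is polynomial in the input size with an absolute exponent.

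**A fixed number of clauses.** The Poisson formula has exactly $m$ clauses with probability $\Omega(n^{-1/2})$. Conditioned on this, its ordered list of clauses is distributed as $\Phi(n,m)$. The failure probability for $\Phi(n,m)$ is therefore $O(n^{-A-1/2})\le n^{-A}$. ∎

## 7. Proof of Theorem 2

Take $A=1$. Let $\nu_d$ be the $d$-th iterate of $\mathcal R$ from the point mass at $0$.

**The fixed point.** Fix $d$, and consider a seeded formula of density $\alpha+o(1)$. Up to total variation distance $o(1)$, the depth-$d$ neighbourhoods of any fixed number of variables are independent Galton–Watson trees. In these trees each variable has $\mathrm{Poisson}(k\alpha/2)$ child clauses of each sign, and each clause has $k-1$ child variables.

On a tree, deletions and pinnings in one branch do not affect the other branches. The projections onto $[-n,n]$ are inactive with probability $1-o(1)$. So the values of $\hat h_d$ at the chosen variables converge in law to independent samples from $\nu_d$.

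Since $0\le F\le\ln2+|y_1|$, each $\nu_d$ has a finite second moment. Proposition 11 and the lower semicontinuity of $W_2$ give
$$W_2(\nu_d,\nu_{d'})\le2^{-kd/5}+2^{-kd'/5}.$$
So $\nu_d$ converges to some $\nu$. Because $F$ is Lipschitz, $\mathcal R$ and $\mathcal B$ are continuous in $W_2$. In particular $\mathcal R\nu=\nu$.

**The mean.** We use the Aizenman–Sims–Starr scheme of comparing $n$ variables with $n-1$. Let $\Psi_{n,p}$ be the Poisson formula of density $\alpha$ on $n$ variables, with $1,\dots,p$ pinned to $0$. Put $\Psi=\Psi_{n,p}$ with $p=p(n)=\lfloor\log_2n\rfloor$, and let $u=n$. Outside a negligible event,
$$L(\Psi)-L(\Psi-u)=\ln\sum_{s=0,1}\exp\Big(-\sum_{(t,C)\in\Pi_s}\ell(\Psi^{s,t},C)\Big).$$

Replacing $\ell$ by $\hat\ell_d$ changes the mean by at most $2Df_d(2)+o(1)$. The resulting expression is bounded in $L^2$, by Lemmas 3 and 7(c) and Proposition 11. By the tree limit, it converges in law to $\ln(e^{-\Sigma_0}+e^{-\Sigma_1})$ formed from $\nu_d$. Letting $n\to\infty$ and then $d\to\infty$ gives
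$$\mathbb EL(\Psi)-\mathbb EL(\Psi-u)\to\mathbb E\ln\big(e^{-\Sigma_0}+e^{-\Sigma_1}\big),\tag{12}$$
where the right side is formed from $\nu$.

The formula $\Psi-u$ is the same pinned model on $n-1$ variables, at density $\alpha(n-k)/(n-1)$. Raising the density to $\alpha$ adds $\mathrm{Poisson}(\alpha(k-1))$ clauses. Each misses the pinned variables with probability $1-o(1)$. Approximating their increments $\ell$ by $\hat\ell_d$ in the same way gives
$$\mathbb EL(\Psi-u)-\mathbb EL(\Psi_{n-1,p(n)})\to\alpha(k-1)\,\mathbb EF(y_1,\dots,y_k).\tag{13}$$

By Lemmas 5 and 6, one additional pin changes $\mathbb EL$ by $O(1)$. Also $p(n)\ne p(n-1)$ only when $n$ is a power of $2$. Sum (12) and (13) over $n$, and then remove the $O(\log n)$ pins. This yields $\frac1n\mathbb EL(\Phi)\to\mathcal B(\nu)$.

**Concentration.** By Lemma 6, $\ln Z(\Phi)=L(\Phi)=Y+z$ outside a negligible event, and $\|Y-\mathbb EY\|_B=O(\sqrt n)$. Hence $|\ln Z(\Phi)-\mathbb EL(\Phi)|\le n^{2/3}$ outside a negligible event. Conditioning on exactly $\lfloor\alpha n\rfloor$ clauses multiplies the failure probability by $O(\sqrt n)$. The theorem follows. ∎
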